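# Swarming for Fairer Scheduling: A Cube-Root Bound for the Online Carpool Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the online carpool problem, in which $T$ edges arrive one at a time and each must be oriented immediately so that all in-degrees and out-degrees stay close. Against an oblivious adversary, an argument of Ajtai et al. forces unfairness $\Omega((\log T)^{1/3})$, while the best upper bound known to us is $O(\sqrt{\log T})$. We show that the lower bound has the correct exponent: a randomized online rule achieves $O((\log T)^{1/3}\log\log T)$ for any number of participants. When there are at most $\exp((\log T)^{2/3})$ participants, we determine the optimum up to a constant factor. The proof compares the schedule with a swarm of noisy threads whose noise is dispersed by mutual attraction.

## 1. Introduction

Consider $n$ participants who share rides. On day $t\le T$ a pair $(u_t,v_t)$ is announced, and one of the two must drive. With $b_t=e_{u_t}-e_{v_t}$, the problem is to choose signs $\chi_t\in\{-1,1\}$ online so as to keep small the *unfairness*

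$$\max_{t\le T}\|x_t\|_\infty,\qquad x_t=\sum_{s\le t}\chi_sb_s .$$

Pairs may repeat. We work under the standard condition on the requests.

**Assumption 1.1.** The sequence of pairs is arbitrary, but it is fixed before the scheduler draws its random bits. The scheduler knows $T$.

The problem goes back to Fagin and Williams [6]. Ajtai et al. [1] proved a cube-root-logarithmic lower bound for randomized rules and left the optimal rate open. Kulkarni, Reis and Rothvoss [10] obtained $O(\sqrt{\log T})$ as a special case of online vector balancing. That rate is optimal for general vectors, so any improvement must use the structure of the carpool problem.

Our approach resembles the work of Pu and Garcia [14] on stochastic optimization. They observed that asynchronous noisy threads, when attracted to their neighbors, acquire the small noise of a large average. A similar effect appears twice in our proof. Linear attraction disperses the noise left by past requests. Cohesion constraints ensure that the scheduler runs out of room only when a whole group of threads deviates at once.

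Our main contribution is a rule with unfairness $O((\log T)^{1/3}\log\log T)$, which settles the exponent. A factor $\log\log T$ remains in general, and we remove it for long horizons. As in [10], the result concerns what online rules can achieve. We make no claim of polynomial running time.

Section 2 describes the approach and earlier work. Section 3 develops the tools, and Section 4 states the main results. Section 5 gives the example behind the lower bound, and Section 6 concludes.

## 2. Preliminaries

Throughout, $C$ and $\kappa$ denote large and small positive absolute constants whose values may change. For an integer $k$ exceeding a sufficiently large absolute constant, put

$$\Delta=k^{20},\qquad M=k(\Delta+1),\qquad \rho=84k,\qquad \theta_j=k+42(2k-j)_+\quad(j\ge1).$$

Thus $k\le\theta_j\le85k$. A real number is *high* if its absolute value exceeds $k$.

### A Gaussian Benchmark

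We will keep $x_t$ dominated, in the sense of convex functions, by a random *reference vector*. This is possible when the reference has constant spread along every requested direction $b_t$. Independent Gaussian coordinates have this property. However, each of them exceeds $k$ with probability $e^{-\Theta(k^2)}$, which leads to the rate $\sqrt{\log T}$. Truncation alone does not help, because two coordinates near the cutoff leave no room along their difference.

### A Swarming-Based Approach

We constrain groups of coordinates instead. Given an integer $a\ge0$ and offsets $d_c\in[0,\infty]$, call a finite vector $y$ *$(a,d)$-cohesive* if

$$\sum_{c\in S}(|y_c|-d_c)\le\theta_{a+1}+\dots+\theta_{a+|S|}\qquad\text{for every index set }S. \tag{2.1}$$

A *flock* is a vector of independent $N(0,1600)$ variables, conditioned to be $(0,0)$-cohesive. Its coordinates are bounded by $85k$, and its law is invariant under changes of their signs.

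### 2.1. Threads and Time-Scales

Each participant is represented by a succession of *threads*, one of which is *current*. The *initial* threads are born at time $0$. The threads born so far form a simple graph $G$.

Request $t$ joins the current threads of $u_t$ and $v_t$, unless they are already adjacent. If a thread thereby reaches degree $\Delta$, it *retires*, and its successor is born at time $t$. We write $c^-$ and $c^+$ for the predecessor and successor of $c$, and $i(c)$ for its participant.

Let $D$ assign a real *deposit* to each thread. Define $z=z[D]$ by $z_c=D_c$ for initial threads, and otherwise by the attraction update

$$z_c=D_c+z_{c^-}+\frac1{2\Delta}\sum_{c'\sim c^-}(z_{c'}-z_{c^-}). \tag{2.2}$$

This is well defined because $c^-$ and all its neighbors are born before $c$. If $c$ is the current thread of participant $i$ at time $t$, put

$$Z_t[D](i)=z_c+\frac1{2\Delta}\sum_{c'\sim c}(z_{c'}-z_c). \tag{2.3}$$

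Only two operations change this vector. A birth adds the new thread's deposit. A new edge between threads $c,c'$ of $u_t,v_t$ adds

$$-\frac{z_c-z_{c'}}{2\Delta}\,b_t. \tag{2.4}$$

In particular, the coordinates of $Z_t[D]$ sum to the total deposit.

Let $\mathbf 1_c$ be a unit deposit at $c$. Set $p_c(t)=Z_t[2\cdot\mathbf 1_{c^-}-\mathbf 1_c]$, with $p_c=0$ for initial threads, and define

$$g_c(t)=\begin{cases}e_{i(c)}-p_c(t),&c\text{ current},\\ Z_t[\mathbf 1_{c^+}]-p_c(t),&c\text{ retired}.\end{cases}$$

The two formulas agree at the moment of retirement. For real *amplitudes* $A_c$ we have

$$\sum_cA_cg_c(t)=\sum_{c\text{ current}}A_ce_{i(c)}+Z_t[D^A], \tag{2.5}$$

where

$$D^A=\sum_{c\text{ retired}}A_c\mathbf 1_{c^+}-\sum_{c\text{ not initial}}A_c(2\cdot\mathbf 1_{c^-}-\mathbf 1_c).$$

A thread therefore keeps its amplitude while it is current and releases it to the attraction dynamics when it retires. The term $p_c$ prevents the released noise from accumulating.

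### 2.2. Swarming for Fairer Scheduling: A Preview of the Main Results

The reference vector will be (2.5), with random amplitudes of size $O(k\log k)$, plus a very small Gaussian vector. Attraction keeps it of size $O(k\log k)$. Cohesion guarantees room along the requested direction unless about $k$ nearby variables are all high. That event has probability $(e^{-\kappa k^2})^k=e^{-\kappa k^3}$, so $k$ of order $(\log T)^{1/3}$ suffices.

### 2.3. Literature Review

Ajtai et al. [1] showed that the optimal deterministic unfairness is $\Theta(n)$ and gave a randomized rule with expected unfairness $O(\sqrt{n\log n})$ at any fixed time. Fiat et al. [8] restricted the requests to a social network. Gupta et al. [9] obtained polylogarithmic bounds for independent random requests. Under Assumption 1.1, Alweiss, Liu and Sawhney [2] achieved $O(\log(nT))$, and [10] improved this to $O(\sqrt{\log T})$. Graphical balanced allocation [4, 12, 13] is related, but it concerns random edges and balances loads rather than driving shares.

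Several of our tools are borrowed. Convex domination was used in online discrepancy in [2]. The transform (3.1) is a functional form of Banaszczyk's construction [3], which [10] brought to the online setting. Isolating rare exceptions in small components follows Beck [5], and Section 4.3 uses the binary rounding of [11]. The attraction mechanism and its analysis through a decreasing sum of squares resemble those in [14]. The new ingredients are the cohesive reference laws, their online construction, and the dispersal of old noise within the reference.

## 3. Preliminary Analysis

Let $\mathcal F$ be the class of convex functions on $\mathbb R^n$ that are $1$-Lipschitz for $\|\cdot\|_\infty$. For $f\in\mathcal F$ and $b=e_u-e_v$, define

$$f^b(x)=\min_{|s|\le2}\max\{f(x+sb+b),\,f(x+sb-b)\}. \tag{3.1}$$

The first lemma turns a sequence of reference vectors into an online rule.

**Lemma 3.1.** Suppose integrable random vectors $R_0,\dots,R_T$ are given for every request sequence, with $\mathbb ER_0=0$ and with the law of $R_t$ depending only on the first $t$ requests. Assume

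$$\mathbb Ef^{b_t}(R_{t-1})\le\mathbb Ef(R_t)+\varepsilon\qquad(f\in\mathcal F,\ 1\le t\le T). \tag{3.2}$$

Then some randomized online rule satisfies, for all $t\le T$ and $H\ge0$,

$$\mathbb P(\|x_t\|_\infty>H+1)\le\mathbb E(\|R_t\|_\infty-H)_++t\varepsilon .$$

*Proof.* See Appendix B.1.

Call $R$ *$\varepsilon$-wide along $b$* if $R=R^0+\tau b$ and there is a $\sigma$-field $\mathcal H$ with two properties. The vector $R^0$ is $\mathcal H$-measurable. Outside an $\mathcal H$-event of probability at most $\varepsilon$, the conditional law of $\tau$ gives mass at most $1/5$ to every interval of length $4$.

**Lemma 3.2.** If an integrable $R$ is $\varepsilon$-wide along $b$, then for every $f\in\mathcal F$ and every integrable random variable $s$,

$$\mathbb Ef^b(R)\le\mathbb Ef(R+sb)+2\varepsilon+\mathbb E(|s|-\tfrac12)_+ .$$

*Proof.* See Appendix B.2.

**Remark 3.3.** The shift $s$ may depend on $R$ arbitrarily. A wide reference can therefore absorb the request and also move by up to $1/2$ along it. We spend this freedom on the attraction step (2.4).

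The next lemma shows that cohesion leaves room unless many coordinates are high.

**Lemma 3.4.** Let $y$ be $(a,d)$-cohesive. Let $u\ne v$ be indices with $d_u\le d_v+1$ and $d_v\le d_u+1$, and suppose

$$a+\#\{c\ne u,v:\ |y_c|-d_c>k\}\le k .$$

Put $m=(y_u+y_v)/2$. For every $|\tau|\le20$, replacing $(y_u,y_v)$ by $(m+\tau,m-\tau)$ preserves $(a,d)$-cohesiveness.

*Proof.* See Appendix B.3.

The last lemma of this section is the noise reduction property of attraction.

**Lemma 3.5.** The following statements hold for every request sequence and at every time.

(a) Each $p_c$ is nonnegative and satisfies $\|p_c\|_2^2\le5/\sqrt\Delta$.

(b) Suppose $|A_c|\le K$ for all $c$, and the joint law of the amplitudes is invariant under changes of individual signs. Then every thread $o$ satisfies

$$\mathbb P\big(|z_o[D^A]|>9K\big)\le2e^{-\kappa\sqrt\Delta}.$$

Moreover, $|z_o[D^A]|$ never exceeds $4K$ times the number of threads.

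*Proof.* See Appendix B.4.

## 4. Main Results

We now construct the amplitudes. By numbering participants in order of appearance, we may assume $n\le2T$, so there are at most $4T$ threads.

Each thread $c$ is born with a variable $Y_c$, distributed as $N(0,1600)$ conditioned on $|Y_c|\le\theta_1$. It also forms a one-element *cluster*, which comes with a flock of dimension $M$, and it *holds* one coordinate of that flock. Let $\Phi\sim N(0,k^{-4}I_n)$. The variables $Y_c$, the flocks and $\Phi$ are mutually independent.

At each request, after inserting its edge and before any new births, we perform two operations.

**Screening.** Some threads are marked as *exposed*; initially none is. For a thread $o$, let $a(o)$ count the exposed threads within graph distance $\rho$ of $o$. For a set $S$ of unexposed threads, the *test* $(o,S)$ is inequality (2.1) for that set, with

$$y=Y,\qquad a=a(o),\qquad d_c=\operatorname{dist}_G(o,c).$$

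Run all tests in order of increasing $|S|$, breaking ties by a fixed rule. At the first failure, permanently expose all of $S$ and restart. Stop when every test passes. The *record* is the list of all test outcomes so far.

**Merging.** An edge of $G$ is *hard* if it has an exposed endpoint. Process newly hard edges in a fixed order. When such an edge joins two clusters of total size at most $M$, merge them and keep the flock of the larger one, breaking ties by a fixed rule. Every member of the smaller cluster receives an unused coordinate of this flock and retains the coordinates it already holds. If the total size exceeds $M$, do nothing.

Let $A_c(t)$ be $Y_c$ plus the sum of the coordinates held by $c$ at time $t$. A thread receives a new coordinate only when its cluster at least doubles. Hence

$$|A_c(t)|\le K:=85k(2+\log_2M)\le Ck\log k .$$

The tests use only absolute values, so the law of the amplitudes is invariant under changes of individual signs. The reference vector is

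$$R_t=\sum_cA_c(t)g_c(t)+\Phi . \tag{4.1}$$

Let $R_t'$ be obtained from $R_{t-1}$ by updating the amplitudes through the screening and merging of request $t$, while keeping the vectors $g_c(t-1)$.

**Lemma 4.1.** The vector $R'_t$ is $Te^{-\kappa k^3}$-wide along $b_t$.

*Proof.* See Appendix B.5.

### 4.1. Arbitrarily Many Participants

For $\delta\in(0,1/2]$, put $L=\max\{3,\log(T/\delta)\}$.

**Theorem 4.2.** Suppose Assumption 1.1 holds. For all $n$, $T$ and $\delta$, there is a randomized online rule such that, with probability at least $1-\delta$,

$$\max_{t\le T}\|x_t\|_\infty\le C\,L^{1/3}\log L .$$

*Proof.* See Appendix C.1.

**Corollary 4.3.** For $T\ge16$, some rule has expected unfairness $O((\log T)^{1/3}\log\log T)$. For polynomially many requests, this is $O((\log n)^{1/3}\log\log n)$.

*Proof.* Take $\delta=1/T$ and use $\|x_t\|_\infty\le T$. ∎

#### 4.1.1. Comparison with General Vector Balancing

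For arbitrary vectors of bounded Euclidean norm, the optimal online discrepancy is $\Theta(\sqrt{\log T})$ [10]. Theorem 4.2 shows that the vectors $e_u-e_v$ are strictly easier. Together with Proposition 5.1 below, it shows that their optimal rate is $(\log T)^{1/3+o(1)}$ whenever $n\ge(\log T)^{1/3}$.

### 4.2. Long Horizons

When the horizon is long relative to $n$, a single flock serves as the reference.

**Theorem 4.4.** Suppose Assumption 1.1 holds. There is a randomized online rule such that, with probability at least $1-\delta$,

$$\max_{t\le T}\|x_t\|_\infty\le C\big(L^{1/3}+\sqrt{\log n}\big).$$

*Proof.* See Appendix C.2.

**Remark 4.5.** Combine Theorem 4.4 with the deterministic $O(n)$ bound of [1] and with Proposition 5.1. For $n\ge2$ and $\log n\le(\log T)^{2/3}$, the optimal expected unfairness is $\Theta(\min\{n,(\log T)^{1/3}\})$.

### 4.3. Carpools of Any Size

In the original problem [6], a group $S_t$ travels on day $t$, and each member's fair share of that ride is $1/|S_t|$. A reduction from groups to pairs already appears in [1].

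**Corollary 4.6.** Suppose the groups are fixed in advance, and put $L'=\max\{3,\log(nT/\delta)\}$. Some randomized online rule, with probability at least $1-\delta$, keeps every participant's number of drives within $C(L')^{1/3}\log L'$ of their total fair share on all $T$ days.

*Proof.* See Appendix C.3.

## 5. A Hard Example

For completeness we give the guessing argument of Ajtai et al. [1] in the form needed here.

**Proposition 5.1.** Let $h\ge1$ be an integer, $n\ge2h$ and $T\ge2^{4h^3}$. For every randomized online rule, some fixed request sequence forces unfairness at least $h$ with probability at least $1/2$.

*Proof.* Use $2h$ participants and divide time into blocks of length $h^3$. At the start of a block, guess their state uniformly from $\{-h+1,\dots,h-1\}^{2h}$.

While the guessed vector lies in this set, two of its coordinates are equal. Request that pair, guess the sign by a fair coin, and update the guessed vector. Its squared norm increases by $2$ at each step, so a coordinate reaches absolute value $h$ within the block. Fill the rest of the block arbitrarily.

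If the unfairness has not yet reached $h$, all guesses in the block are correct with conditional probability at least $(2h)^{-2h}2^{-h^3}\ge2^{-3h^3}$. There are at least $2^{3h^3}$ blocks, so the unfairness reaches $h$ with probability at least $1-1/e$. The requests are independent of the rule's random bits. Averaging over them gives a fixed sequence. ∎

## 6. Conclusions

We have shown that the optimal unfairness of randomized carpool scheduling grows like the cube root of $\log T$, up to a factor $\log\log T$. Cohesion makes failure a collective event, and attraction makes the construction independent of the number of participants.

The remaining factor comes only from the number of flock coordinates that one thread may hold. We leave open whether it can be removed for all $n$, and whether the rate can be attained in polynomial time. Our bounds cover all days simultaneously and hence depend on $T$. We do not obtain a bound in terms of $n$ alone for one fixed day of an arbitrarily long sequence.

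## Appendix A. Main Notations

| Symbol | Meaning |
|---|---|
| $b_t,\ x_t$ | Requested direction and vector of imbalances |
| $k,\ \theta_j$ | Scale parameter and cohesion thresholds |
| $G,\ \Delta$ | Graph of threads and its degree bound |
| $c^-,\ c^+$ | Predecessor and successor of thread $c$ |
| $z[D],\ Z_t[D]$ | Attraction dynamics on threads and on participants |
| $A_c,\ g_c$ | Amplitude and direction of thread $c$ |
| $\rho,\ M$ | Screening radius and flock dimension |
| $K$ | Bound on the amplitudes |
| $R_t,\ \Phi$ | Reference vector and its small Gaussian part |

## Appendix B. Proofs of Preliminary Results

### B.1. Proof of Lemma 3.1

The maximum in (3.1) is jointly convex in $(x,s)$ and $1$-Lipschitz in $x$. Therefore $f^b\in\mathcal F$. For $|s|\le2$, the interval $[s-1,s+1]$ contains $1$ or $-1$, so convexity gives

$$\min\{f(x+b),f(x-b)\}\le f^b(x). \tag{B.1}$$

We construct the rule inductively so that

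$$\mathbb Ef(x_t)\le\mathbb Ef(R_t)+t\varepsilon\qquad\text{for all }f\in\mathcal F. \tag{B.2}$$

For $t=0$ this is Jensen's inequality.

Given the requests so far, $x_{t-1}$ has a known law with finite support $X$. A vector $\pi\in[0,1]^X$ specifies the probability of choosing $\chi_t=1$ in each state. The payoff

$$\Psi(\pi,f)=\mathbb E_\pi f(x_t)-\mathbb Ef(R_t)$$

is affine in each argument and continuous in $\pi$. By (B.1), the induction hypothesis and (3.2),

$$\min_\pi\Psi(\pi,f)\le\mathbb Ef^{b_t}(x_{t-1})-\mathbb Ef(R_t)\le t\varepsilon .$$

The set $[0,1]^X$ is compact and convex, and $\mathcal F$ is convex. The minimax theorem [7] therefore gives $\min_\pi\sup_f\Psi=\sup_f\min_\pi\Psi$. A minimizing $\pi$ satisfies (B.2) and depends only on the first $t$ requests.

To finish, apply (B.2) to $f(x)=(\|x\|_\infty-H)_+$ and use Markov's inequality. ∎

### B.2. Proof of Lemma 3.2

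Clipping $s$ to $[-1/2,1/2]$ changes $\mathbb Ef(R+sb)$ by at most $\mathbb E(|s|-1/2)_+$. We may thus assume $|s|\le1/2$. We always have $f^b(R)\le f(R)+1\le f(R+sb)+2$, which accounts for the exceptional event.

Outside that event, condition on $\mathcal H$ and put

$$\varphi(\tau)=f(R^0+\tau b),\qquad\varphi^*(\tau)=f^b(R^0+\tau b).$$

If $\varphi$ is nondecreasing, then $\varphi^*(\tau)\le\varphi(\tau-1)\le\varphi(\tau+s)$. The nonincreasing case is symmetric.

Otherwise $\varphi$ tends to infinity in both directions, and there is an $\alpha$ with $\varphi(\alpha)=\varphi(\alpha+2)$. Its minimum is attained in $[\alpha,\alpha+2]$. Put $\eta=\varphi(\alpha)-\min\varphi$. By convexity, $\varphi$ has slope at least $\eta/2$ to the right of $\alpha+2$. For $\tau\ge\alpha+3$, using the shift $-2$ in (3.1) gives

$$\varphi^*(\tau)\le\varphi(\tau-1)\le\varphi(\tau+s)-\eta/4 .$$

By symmetry, $\varphi^*(\tau)\le\varphi(\tau+s)-\eta/4$ also holds for $\tau\le\alpha-1$.

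On the remaining interval, which has length $4$, use the shift $\alpha+1-\tau$. This gives $\varphi^*(\tau)\le\varphi(\alpha)\le\varphi(\tau+s)+\eta$. The conditional expectation of $\varphi^*(\tau)-\varphi(\tau+s)$ is therefore at most $\frac15\eta-\frac45\cdot\frac\eta4=0$. ∎

### B.3. Proof of Lemma 3.4

We check (2.1) for the modified vector and a set $S$. Every $\theta_j$ is at least $k$, so we may discard from $S$ all indices $c\ne u,v$ with $|y_c|-d_c\le k$. Sets containing neither $u$ nor $v$ are unaffected.

Suppose $S$ contains both. If $|m|\ge|\tau|$, then $|m+\tau|+|m-\tau|=2|m|\le|y_u|+|y_v|$, and the inequality persists. If $|m|<|\tau|$, both new values have absolute value at most $40\le k$, and the inequality follows from the one for $S\setminus\{u,v\}$.

Suppose $S$ contains $u$ but not $v$; the opposite case is symmetric. Put

$$j=a+|S|\le k+1,\qquad \Sigma=\sum_{c\in S\setminus\{u\}}(|y_c|-d_c).$$

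We may assume the offsets involved are finite. Average the original inequalities for $S\setminus\{u\}$ and $S\cup\{v\}$. Since $\theta_j-\theta_{j+1}=42$, we obtain

$$\Sigma+|m|-\frac{d_u+d_v}2\le\theta_{a+1}+\dots+\theta_j-21 .$$

The claim follows from $d_v\le d_u+1$ and $|m+\tau|\le|m|+20$. ∎

### B.4. Proof of Lemma 3.5

**A backward walk.** Start a walk at a thread $o$. From a non-initial thread $c$, it moves to $c^-$ with probability $1/2$, and otherwise *jumps* to a uniform neighbor of $c^-$. It stops at an initial thread. Birth times strictly decrease along the walk.

Let $w_c$ be the probability of visiting $c$. By (2.2), $z_o[D]=\sum_cw_cD_c$. Put $q_c=w_{c^+}$, with $q_c=0$ for current $c$. Then

$$w_c=\sigma_c+\tfrac12q_c+J_c,\qquad J_c=\frac1{2\Delta}\sum_{c'\sim c}q_{c'}, \tag{B.3}$$

where $\sigma=\mathbf 1_o$ and $J_c$ is the probability of entering $c$ by a jump.

**A sum-of-squares inequality.** Consider any nonnegative solution of (B.3) with a source $\sigma\ge0$. Let $X_c$ equal $q_c$ with probability $1/2$, each neighboring $q_{c'}$ with probability $1/(2\Delta)$, and $0$ otherwise. Then $\mathbb EX_c=w_c-\sigma_c$ and

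$$\sum_c\mathbb EX_c^2\le\sum_cq_c^2=\sum_{c\text{ not initial}}w_c^2 .$$

It follows that

$$\sum_c\operatorname{Var}X_c+\sum_{c\text{ initial}}w_c^2\le2\sum_c\sigma_cw_c . \tag{B.4}$$

We will also use the elementary bounds

$$\operatorname{Var}X_c\ge\frac1{4\Delta}\sum_{c'\sim c}(q_c-q_{c'})^2,\qquad\operatorname{Var}X_c\ge\tfrac12(q_c-\mathbb EX_c)^2 . \tag{B.5}$$

**Jumps spread the walk.** For $\sigma=\mathbf 1_o$, inequalities (B.4) and (B.5) give $\sum_{\text{edges}}(q_c-q_{c'})^2\le4\Delta$. Set $y_c=(q_c-32/\Delta)_+$.

Fix a time $s$. As $c$ ranges over the threads current at time $s$, the events that the walk moves from $c^+$ to $c$ are disjoint, because its birth time crosses $s$ only once. These events have probabilities $q_c/2$. Hence at most $\Delta/16$ threads in the support of $y$ are current at any one time.

A neighbor born no later than $c$ is current at the birth of $c$. Thus each thread has at most $\Delta/16$ such neighbors in the support of $y$. On each edge inside that support, apply $2y_cy_{c'}\le4y_c^2+y_{c'}^2/4$, where $c$ is born no earlier than $c'$. This gives

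$$2\sum_{\text{edges}}y_cy_{c'}\le\frac\Delta2\|y\|_2^2 .$$

The support of $y$ consists of retired threads, which have degree exactly $\Delta$. Therefore

$$\frac\Delta2\|y\|_2^2\le\sum_{\text{edges}}(y_c-y_{c'})^2\le4\Delta .$$

By the Cauchy–Schwarz inequality,

$$J_c\le\frac{16}\Delta+\frac{\|y\|_2}{2\sqrt\Delta}\le\frac2{\sqrt\Delta}. \tag{B.6}$$

**Part (a).** Let $c$ be non-initial. By (B.3),

$$z_o[2\cdot\mathbf 1_{c^-}-\mathbf 1_c]=2w_{c^-}-w_c=2\cdot\mathbf 1\{o=c^-\}+2J_{c^-}.$$

Formula (2.3) is a convex combination in which the retired thread $c^-$ has weight at most $1/(2\Delta)$. Hence every coordinate of $p_c$ lies in $[0,\,1/\Delta+4/\sqrt\Delta]$. The coordinates sum to $1$, which proves (a).

**Part (b).** Write $w=w^0+w'$, where $w^0$ counts visits before the first jump. Then $\sum_cw^0_c\le2$. Since $w'_c=\frac12w'_{c^+}+J_c$, the bound (B.6) gives $w'_c\le4/\sqrt\Delta$.

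The function $w'$ solves (B.3) with $\sigma_c$ equal to the probability that the first jump lands at $c$. This source satisfies $\sum_c\sigma_c\le1$ and $\sigma\le w'$. Applying (B.4) and the second bound in (B.5) to $w'$ yields

$$\sum_{c\text{ initial}}(w'_c)^2\le\frac8{\sqrt\Delta},\qquad\sum_c(w'_c-w'_{c^+})^2\le\frac{40}{\sqrt\Delta}. \tag{B.7}$$

Here and below, values at unborn threads are zero.

We have $z_o[D^A]=\sum_c\gamma_cA_c$, where

$$\gamma_c=\begin{cases}(w_{c^+}-w_c)+2(w_c-w_{c^-}),&c\text{ not initial},\\(w_{c^+}-w_c)+w_c,&c\text{ initial}.\end{cases}$$

In particular $|\gamma_c|\le4$, which gives the deterministic bound. Split $\gamma=\gamma^0+\gamma'$ according to $w=w^0+w'$. Then $\sum_c|\gamma^0_c|\le8$, while (B.7) gives $\sum_c(\gamma'_c)^2\le C/\sqrt\Delta$.

The first part contributes at most $8K$. Given their absolute values, the amplitudes have independent fair signs. Hoeffding's inequality therefore bounds the second part by $K$, except with probability $2e^{-\kappa\sqrt\Delta}$. ∎

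### B.5. Proof of Lemma 4.1

**High variables are sparse.** Every exposed thread has a high value of $Y$. Indeed, when a test $(o,S)$ fails, the inequality for $S\setminus\{c\}$ holds for each $c\in S$, and this forces $|Y_c|>k$.

The graph $G$ is deterministic, and its balls of radius $\rho$ contain at most $\Delta^{\rho+1}=e^{O(k\log k)}$ threads. The probability that some ball contains $k$ high variables $Y_c$ is at most

$$4T\big(2\Delta^{\rho+1}e^{-k^2/3200}\big)^k\le Te^{-\kappa k^3}. \tag{B.8}$$

Outside this event, every component of hard edges has fewer than $k$ exposed threads. Otherwise, since its exposed threads are connected by steps of length at most $2$, some $k$ of them would lie in a ball of radius $2k$. Such components have at most $M$ threads, so no merger is refused.

The conditioning event of a flock contains $[-k,k]^M$ and has probability at least $1/2$. A given flock therefore has $k$ or more high coordinates with probability at most

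$$2\big(2Me^{-k^2/3200}\big)^k\le e^{-\kappa k^3}. \tag{B.9}$$

**Conditioning on the record.** Fix a record that can occur, together with compatible values of the exposed variables. We claim that the unexposed variables produce this record exactly when they pass all the current tests.

Necessity is clear. For sufficiency, failed tests involve only exposed variables, and the truncation $|Y_c|\le\theta_1$ follows from the test $(c,\{c\})$. It remains to consider a test $(o,S)$ that passed earlier, with count $a$ and distances $d$.

Split $S$ into three parts. Let $S_0$ contain the threads now exposed with $d_c\le\rho$, let $S_1$ contain the other threads now exposed, and let $S_2$ contain the unexposed ones. We bound their contributions to the earlier test.

- The set $S_0$ is empty or passed in the same scan. It contributes at most $\theta_{a+1}+\dots+\theta_{a+|S_0|}$.
- The present count at $o$ is at least $a+|S_0|$, and distances have not increased. By the current test $(o,S_2)$, the set $S_2$ contributes at most the sum of the next $|S_2|$ thresholds.
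- Each member of $S_1$ contributes at most $85k-\rho=k$.

Adding these bounds shows that the earlier test passes, which proves the claim.

**Choosing a line.** Let $c,c'$ be the threads of $u_t,v_t$. If neither is exposed, let $(U,V)=(Y_c,Y_{c'})$. Otherwise their edge is hard, so they belong to one cluster outside the event in (B.8). In that case let $(U,V)$ be their coordinates in its flock. The choice depends only on the record, which is independent of the flocks. Records for which no choice is available are included in the exceptional event.

Put

$$\tau=\frac{U-V}2,\qquad r=p_c(t-1)-p_{c'}(t-1),\qquad\Phi^0=\Phi-\tau r .$$

Let $\mathcal H$ be generated by the record, $U+V$, $\Phi^0$, and all variables $Y$ and flock coordinates other than $U,V$. Since $g_c(t-1)-g_{c'}(t-1)=b_t-r$, the vector $R'_t-\tau b_t$ is $\mathcal H$-measurable.

By the claim above, or by the definition of a flock, the conditional density of $\tau$ is proportional to

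$$\exp\Big(-\frac{\tau^2}{1600}-\frac{k^4}2\|\Phi^0+\tau r\|_2^2\Big) \tag{B.10}$$

on the interval where the relevant cohesion inequalities hold. This interval is $\mathcal H$-measurable. Except with the probabilities in (B.8) and (B.9), it contains $[-20,20]$ by Lemma 3.4. For the variables $Y$, apply that lemma at each center $o$. Its hypotheses hold because $c\sim c'$, and because all threads counted in it are high and within distance $\rho$ of $o$.

Lemma 3.5(a) gives $k^4\|r\|_2^2\le10k^{-6}$. Hence (B.10) is a Gaussian function with inverse variance between $1/800$ and $1/400$. The absolute value of its mode is at most

$$800k^4|\langle\Phi^0,r\rangle|\le800k^4|\langle\Phi,r\rangle|+Ck^{-5}.$$

The variable $k^4\langle\Phi,r\rangle$ is centered Gaussian with variance at most $10k^{-6}$. The mode therefore lies in $[-1,1]$ except with probability $e^{-\kappa k^6}$.

Outside these exceptional events, every interval of length $4$ has conditional probability at most

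$$\frac4{40\,e^{-21^2/800}}<\frac15 . \tag{B.11}$$

Summing the exceptional probabilities and decreasing $\kappa$ completes the proof. ∎

## Appendix C. Proofs of Main Results

### C.1. Proof of Theorem 4.2

The reference (4.1) has mean zero, and its law depends only on the first $t$ requests. We verify (3.2) by following its changes during request $t$.

First, passing from $R_{t-1}$ to $R'_t$ adds terms containing previously unused flock coordinates. By sign symmetry, these have mean zero given $Y$, $\Phi$ and the coordinates already in use. Jensen's inequality gives

$$\mathbb Ef^{b_t}(R_{t-1})\le\mathbb Ef^{b_t}(R'_t).$$

Second, updating the vectors $g_c$ changes $R'_t$ to $R'_t+sb_t$. Here $s=0$ if the edge was already present. Otherwise $s$ is the coefficient in (2.4), with $z=z[D^A]$. Since $9K/\Delta\le1/2$, Lemma 3.5(b) gives

$$\mathbb E(|s|-\tfrac12)_+\le CKTe^{-\kappa\sqrt\Delta}.$$

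Third, retirement leaves the reference unchanged, and new threads add independent centered terms. Hence $\mathbb Ef(R'_t+sb_t)\le\mathbb Ef(R_t)$.

Combining these steps with Lemmas 3.2 and 4.1 proves (3.2) with $\varepsilon=Te^{-\kappa k^3}$, after decreasing $\kappa$.

It remains to bound the reference. If $|z_o[D^A]|\le9K$ for all threads $o$, then (2.3) and (2.5) give $\|R_t-\Phi\|_\infty\le10K$. Lemma 3.5(b) and the Gaussian tail of $\Phi$ therefore yield

$$\mathbb E(\|R_t\|_\infty-10K-1)_+\le CKT^2e^{-\kappa\sqrt\Delta}+CTe^{-k^4/2}\le T^2e^{-\kappa k^3}.$$

By Lemma 3.1 and a union bound over $t$,

$$\mathbb P\Big(\max_{t\le T}\|x_t\|_\infty>10K+2\Big)\le2T^3e^{-\kappa k^3}.$$

Take $k=\lceil CL^{1/3}\rceil$ with $C$ sufficiently large. The right-hand side is then at most $\delta$, and $K=O(L^{1/3}\log L)$. ∎

### C.2. Proof of Theorem 4.4

Take $k=\lceil C(L^{1/3}+\sqrt{\log n})\rceil$, and let every $R_t$ be the same flock $W$ of dimension $n$. For $C$ sufficiently large, (B.9) holds with $n$ in place of $M$.

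For a pair $u,v$, condition on $W_u+W_v$ and on the other coordinates. The variable $\tau=(W_u-W_v)/2$ then has density proportional to $e^{-\tau^2/1600}$ on an interval. By Lemma 3.4, this interval contains $[-20,20]$ except with probability $e^{-\kappa k^3}$. By (B.11), $W$ is $e^{-\kappa k^3}$-wide along $e_u-e_v$.

Lemma 3.2 with $s=0$ gives (3.2) with $\varepsilon=2e^{-\kappa k^3}$. Since $\|W\|_\infty\le85k$, Lemma 3.1 bounds the unfairness by $85k+1$, except with probability $2T^2e^{-\kappa k^3}\le\delta$. ∎

### C.3. Proof of Corollary 4.6

Let $\ell=\lceil\log_2(2T)\rceil$. Each day, round the shares of the group up or down to multiples of $2^{-\ell}$ so that they still sum to $1$. Over all days, this changes each participant's total by at most $1$.

Run $\ell$ independent instances of Theorem 4.2, each with horizon $nT$ and failure probability $\delta/\ell$. On each day, process the levels $j=\ell,\dots,1$ in turn. At level $j$, an even number of shares are odd multiples of $2^{-j}$. Pair their owners, submit the pairs to instance $j$, and transfer $2^{-j}$ within each pair according to the returned sign.

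The shares remain nonnegative, sum to $1$, and stay supported on the day's group. After level $1$ they are integers, so they identify a driver.

The requests of instance $j$ depend only on the groups and on the instances with larger index. Conditionally on those instances, Assumption 1.1 holds for instance $j$. With probability at least $1-\delta$, all instances thus have unfairness at most some $H\le C(L')^{1/3}\log L'$. The total error of every participant is then at most $1+\sum_j2^{-j}H\le1+H$. ∎
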